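# Class numbers of maximal unipotent subgroups and parabolic bundles along a cusp

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Higman's conjecture on the class numbers of maximal unipotent subgroups fails in rank at most 36 in every classical type. In each of the families $GL_n$, $Sp_{2n}$, $SO_{2n+1}$, $SO_{2n}$ it holds for at most 35 values of $n$. For every other $n$ it fails even in fixed characteristic, for a set of primes of positive density. The class number of the Borel subgroup of $GL_{36}(\mathbb F_q)$ is not a polynomial either. The obstruction is a holomorphic form on a Hurwitz space of dimension 34.

## Introduction

A conjecture going back to Higman [Hi] says that the number $k(U_n(q))$ of conjugacy classes of the unitriangular group over $\mathbb F_q$ is a polynomial in $q$. Goodwin and Röhrle [GR] extended it to Chevalley groups in good characteristic. It was verified for $n\le13$ by Vera-López and Arregi, for $n\le 16$ by Pak and Soffer [PS], and for all types of rank at most 8 except $E_8$ by Goodwin, Mosch and Röhrle [GMR]. On the negative side, Halasi and Pálfy [HP] found pattern groups with non-polynomial class number. Pak and Soffer showed that such a group contributes to $k(U_{59}(q))$, and conjectured failure for all $n\ge59$. The difficulty is to exclude cancellation between contributions.

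Evseev [Ev] and Mozgovoy [Mo] recast the problem as a count of indecomposable objects. Here the objects are free modules on a plane with a flag along a cuspidal curve. Their matrix description resembles that of bundles on the cuspidal cubic [BBDG]. A weighted blow-up leads to weighted projective lines of type $(2,3,t)$, which Kussin, Lenzing and Meltzer [KLM] related to nilpotent operators. We expand around $q=1$ and isolate an extreme Hodge number to which all contributions have the same sign.

There are two parts. The first concerns quiver bundles on weighted projective lines. Proposition 1.3 uses reflections to bound the Hodge level of their counting invariants in total rank at most 36, leaving only the ranks $(18,18)$. Proposition 1.5 treats this case by means of the holomorphic form of Proposition 1.4.

The second part expresses class numbers through these invariants to first order at $q=1$ (Proposition 2.6). The results in the abstract are Theorem 2.7 and Corollaries 2.8 and 2.9. The Pak–Soffer conjecture is not obtained in full: at most 19 values of $n$, which the proof does not locate, remain undecided.

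Finite fields have sufficiently large characteristic, and dimensions are computed over $\mathbb C$. We write $|X|$ for the number of $\mathbb F_q$-points. The *mass* of a family of objects is $\sum 1/|\mathrm{Aut}|$. Indecomposable means absolutely indecomposable.

By Katz's theorem [Ka, Theorem 6.1.2], integral combinations of schemes over a finitely generated ring $R\subset\mathbb C$ that have equal counts over all finite $R$-fields have equal Hodge–Deligne polynomials. So a $\mathbb Q(q)$-combination $f$ of point counts has a Hodge–Deligne polynomial, which we write as $\sum_{m\in\mathbb Z}f_m(q)u^m$ by setting $uv=q$. Regularity and values at $q=1$ refer to the $f_m$. The *level* of $f$ is the largest $|m|$ with $f_m\ne0$, and $f$ is *Tate* if $f_m=0$ for $m\neq0$. We put $\operatorname{top}f=f_{34}$, and write $f\equiv g$ if $f-g$ has level at most 33.

A variety of dimension $d$ has level at most $d$. If $d=34$, then $\operatorname{top}$ is the sum of the geometric genera of its 34-dimensional components. The mass of a bounded family of bundles depending on $d$ parameters also has level at most $d$, even with a constructible weight in $\mathbb Q(q)$. Indeed, the family is stratified by gerbes over varieties of dimension at most $d$, and on each stratum $1/|\mathrm{Aut}|$ is a $\mathbb Q(q)$-combination of the counting functions of finite covers.

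## 1. Quiver bundles on weighted projective lines

### 1.1. The curves $C_t$

Let $S=k[X,Y]$ with $\deg X=2$, $\deg Y=3$, and let $D$ be the point $X^3=Y^2$ of the stack $\mathbb P(2,3)$. Let $C_t$ be the $t$-th root stack along $D$. This is the weighted projective line of type $(2,3,t)$ [GL]. Its category of coherent sheaves is hereditary, with dualizing sheaf $\omega=\mathcal O(1)(-D/t)$. A bundle on $C_t$ is a graded free $S$-module with a $t$-step filtration of its fibre at $D$. Equivalently, it is a parabolic bundle on $\mathbb P^1$ with three marked points.

A class $\beta\in K_0(C_t)$ of rank $r\ge1$ has three multiplicity vectors $\beta^{(j)}$, and $2\chi(\beta,\beta)=\sum_j|\beta^{(j)}|^2-r^2$. The stack of sheaves of class $\beta$ is smooth of dimension $-\chi(\beta,\beta)\le p(r)-1$, where
$$p(r)=1-r^2+\lfloor r^2/4\rfloor+\lfloor r^2/3\rfloor+\tbinom r2 .$$
We set $p(0)=0$. The values we need are:

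| $r$ | $\le5$ | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 | 14 | 15 | 16 | 17 | 18 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| $p(r)$ | 0 | 1 | 1 | 2 | 3 | 4 | 5 | 7 | 8 | 10 | 12 | 14 | 16 | 19 |

**Lemma 1.1.** *In a bounded family of bundles of rank $r\le18$, the simple ones depend on at most $p(r)$ parameters, the decomposable ones on at most $p(r-1)$, and the others on at most $p(r-1)-1$. The simple bundles of class $\beta$, if any, form a unirational family of dimension $1-\chi(\beta,\beta)$.*

*Proof.* The generic splitting type on $\mathbb P(2,3)$ is dense, and the filtrations at $D$ form a flag variety. This gives the assertions on simple bundles.

Consider pairs $(E,u)$ with $u$ nilpotent. Put $I=\operatorname{im}u$, $K=\ker u$ and $K'=K\cap I$. Given $(I,u|_I)$, the pair is recovered from the sheaf $K/K'$, its extension $K$ by $K'$, and an extension of $I$ by $K$ with prescribed restriction to $uI$. Since $[I/uI]=[K']$, these data have stack dimension $-\chi(K,K)$. Inductively, the pairs with given classes $\ker u^i/\ker u^{i-1}$, of ranks $r_i>0$, have dimension at most $\sum(p(r_i)-1)$.

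Over a $z$-parameter family of indecomposables, the pairs $(E,u)$ have dimension $z-1$. If these bundles are not simple, the general $u$ is nonzero. Finally, $\sum p(r_i)\le p(r-1)$ for every partition of $r$ with at least two parts. Both remaining bounds follow. ∎

### 1.2. Counting invariants and reflections

Filter a bundle on $C_t$ by the degrees $w$ of the summands $\mathcal O(w)$ of its underlying bundle. The graded pieces are sums of line bundles $\ell(w,i)$, meaning $\mathcal O(w)$ with a jump at step $i$. The multiset of these is the *type* of the bundle. We call $w$ the *position* and $i$ the *label*.

A *twisted cycle* is a quiver whose graph is a cycle with $a\ge2$ vertices, with a line bundle $L$ attached to each arrow $v\to v'$ (compare [MS]). Types and classes now have one component for each vertex. Set
$$M(\tau)=\sum_{(E_v)\text{ of type }\tau}\frac{q^{\sum_{v\to v'}\hom(E_v,E_{v'}\otimes L)}}{\prod_v|\mathrm{Aut}\,E_v|},\qquad
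\langle\gamma,\gamma'\rangle=\sum_v\chi(\gamma_v,\gamma'_v)-\sum_{v\to v'}\chi(\gamma_v,\gamma'_{v'}\otimes L).$$
Form the series $M=\sum M(\tau)\mathbf x^\tau$, with the product $\mathbf x^{\tau'}\mathbf x^{\tau''}=q^{-\langle\tau'',\tau'\rangle}\mathbf x^{\tau'+\tau''}$.

We say that $\tau=\tau'+\tau''$ has a *gap* if both parts are nonempty and all positions in $\tau'$ exceed all those in $\tau''$ by a fixed large constant. Then the bundles split accordingly. There are no maps from the upper part to the lower part, even with the twists $L$, and the spaces of maps in the other direction have dimension $\chi$. Hence
$$M(\tau)=q^{-\langle\tau'',\tau'\rangle}M(\tau')M(\tau'').\tag{1.1}$$

Fix an additive real degree function on classes whose value on $\ell(w,i)$ is $w+O(1)$. As in the Harder–Narasimhan recursion, there is a unique factorization $M=\prod_\mu(1+\Omega_\mu)$ in decreasing order, with $\Omega_\mu$ supported on types of slope $\mu$. Denote its coefficients by $\Omega(\tau)$.

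**Lemma 1.2.** *If $\tau$ has a gap, then $\Omega(\tau)=0$.*

*Proof.* Work modulo the ideal spanned by types not contained in $\tau$. By (1.1), $M=M'M''$, where the factors involve only subtypes of $\tau'$ and of $\tau''$ respectively. The factorization of $M$ is the concatenation of theirs. ∎

So the sum $\Omega(\gamma)$ of the $\Omega(\tau)$ of class $\gamma$ is finite. Let $M_T(\gamma)$ be the sum of the $M(\tau)$ of class $\gamma$ with positions in $[-T,T]$. For large $T$,
$$\Omega(\gamma)=M_T(\gamma)+\sum_{\gamma=\gamma_1+\dots+\gamma_s,\ s\ge2}c_{\gamma_1,\dots,\gamma_s}(q)\prod_iM_T(\gamma_i).\tag{1.2}$$
If $\gamma$ lives at one vertex, then $M_T(\gamma)$ is Tate, because the filtrations of a given type form an affine bundle over a product of flag varieties.

Call a quantity attached to total rank $n$ *small* if its level is at most $16n/17$. Products of small quantities are small for the sum of the ranks.

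**Proposition 1.3.** *If $\gamma$ has total rank $n\le36$, then $\Omega(\gamma)$ is small, unless $a=2$ and the ranks are $(18,18)$.*

*Proof.* We use induction on $n$, for all twisted cycles at once. If all ranks equal $r\le17$, then Lemma 1.1 and (1.2) bound the level by $ap(r)\le16n/17$. Otherwise some vertex $i$ has $2r_i>r_{i-1}+r_{i+1}$. We may assume that $\gamma$ does not live at $i$ alone.

By Serre duality, reversing an arrow and replacing $L$ by $L^{-1}\omega$ multiplies $M(\tau)$ by $q^{-\chi(\tau_v,\tau_{v'}\otimes L)}$. This rescaling is an isomorphism of the two algebras, so it changes $\Omega(\gamma)$ by a power of $q$. We may therefore take $i$ to be a sink. Its two arrows form one map $H\to E_i$, with $H$ of rank $r_{i-1}+r_{i+1}$.

*Step 1: removing the cokernel.* Write a type as $(\sigma,\rho)$, where $\rho$ is the part at $i$. Let $\mathcal B$ be the algebra of series in which, for fixed $\sigma$ and rank, the positions in $\rho$ are bounded below. Let $\mathcal B^+$ and $\mathcal B^-$ be the subalgebras where, in each rank, the positions in $\sigma$ are bounded below and above respectively. Summation over the types in each class, written $f\mapsto\bar f$, is finite and multiplicative on $\mathcal B^+$ and on $\mathcal B^-$. The same holds on series with all positions bounded above.

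Write $M=M_+M_-$, collecting slopes $>0$ and $\le0$. By Lemma 1.2, positions are bounded below in $M_+$ and above in $M_-$. Let $I=I_+I_-$ be the part of $M$ with $\sigma=0$, and put $A=MI^{-1}$. The argument of Lemma 1.2 shows that $A$ vanishes on any type with a gap whose lower part lies at $i$. Thus $A\in\mathcal B$, and
$$N:=M_-I_-^{-1}=M_+^{-1}AI_+\in\mathcal B^- .$$
We obtain $A=PQ$, with $P=M_+I_+^{-1}\in\mathcal B^+$ and $Q=I_+NI_+^{-1}\in\mathcal B^-$.

Also factor $A=A_+A_-$ according to $\deg\sigma>0$ or $\deg\sigma\le0$. Then $A_+=PZ$ and $Q=ZA_-$ for some $Z\in\mathcal B$. The first equation recursively determines the coefficients of $Z$ with $\deg\sigma\le0$, and the second those with $\deg\sigma>0$. Induction on the rank gives $Z\in\mathcal B^+\cap\mathcal B^-$ and $A_\pm\in\mathcal B^\pm$.

Both equations can therefore be summed over types. By the induction hypothesis $\bar P$ and $\bar Q$ are small in ranks below $n$, and hence so are $\bar Z$ and $\bar A_\pm$. Modulo small quantities,
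$$\Omega(\gamma)=\bar M_+(\gamma)+\bar M_-(\gamma)=\bar P(\gamma)+\bar Q(\gamma)=\bar A_+(\gamma)+\bar A_-(\gamma).\tag{1.3}$$

Now take the twisted cycle in which $H\to E_i$ is replaced by $K\to H$. Let $M'$ be its series, and put $A'=I^{-1}M'$. The same argument with the order reversed gives (1.3) for $M'$ and $A'$.

*Step 2: the reflection.* Keep $\sigma$, but remember only the class of $\rho$. Then $A$ is the mass of generically surjective maps $H\to E_i$. To see this, restrict the positions of $E_i$ to be $\ge-T$ with $T$ large, and filter $E_i$ by the saturated image. The restriction is then equivalent to the same restriction on the quotient, and the mass of extensions is $q^{-\chi}$. This is exactly the identity $M=AI$. Filtering $K$ by the kernel shows likewise that $A'$ counts subsheaves $K\subset H$.

The substitution $s:[K]\mapsto[H]-[K]$ identifies the two forms $\langle\ ,\ \rangle$. Let $\Theta$ be the series of masses of torsion sheaves at $i$; its coefficients lie in $\mathbb Q(q)$. Count generically surjective maps from $H$ to coherent sheaves, filtering once by the torsion subsheaf and once by the image. This gives $\Theta A=s(A')\Theta$.

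Conjugation by $\Theta$ does not change $\sigma$, so $A_\pm=\Theta^{-1}s(A'_\pm)\Theta$. Thus $\bar A_\pm(\gamma)$ is a finite $\mathbb Q(q)$-combination of coefficients of $\bar A'_\pm$ of rank $r_{i-1}+r_{i+1}-r_i<r_i$ at $i$. These are small by induction, and (1.3) concludes the proof. ∎

### 1.3. A holomorphic form on a Hurwitz space

Consider coprime binary forms of degree 18 with factorizations
$$F+G+H=0,\qquad F=F_1F_2,\quad G=G_1G_2G_3,\quad H=H_1\cdots H_{18},$$
where the factors have degrees 9, 6 and 1 respectively. Require that $H/F$ have 34 distinct branch points outside $\{0,-1,\infty\}$. Let $W$ be the space of these data modulo rescalings and $GL_2$. It has dimension 34. It is irreducible, because the three discriminants are distinct irreducible hypersurfaces and the monodromy on the roots is $S_{18}^3$.

**Proposition 1.4.** *The geometric genus of $W$ is positive.*

*Proof.* Let $b_1,\dots,b_{34}$ be the branch points of $H/F$. Factor the Jacobian of $F,G$ into linear forms $z_1\cdots z_{34}$. Let $R$ be the product of the resultants of all pairs of factors of $F$, of $G$, and of $H$. Define
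$$\eta=\frac{\operatorname{Disc}(F)^2\operatorname{Res}(F,G)}{R\,\prod_{i<j}\det(z_i,z_j)}\;db_1\wedge\dots\wedge db_{34}.$$
The fraction is $SL_2$-invariant, of degree $68+36-(9+12+17)-66=0$. So $\eta$ is a nonzero regular form on $W$. Since $\prod b_i=\pm\operatorname{Disc}H/\operatorname{Disc}F$, permuting the roles of $F,G,H$ in the formula changes only its sign.

Order the branch points, and normalize $\overline M_{0,37}$ in the resulting cover. This compactification has quotient singularities, so it suffices to show that $\eta$ has positive logarithmic order along every boundary divisor. We compute with admissible covers [HM].

Along such a divisor the target is $Y_0\cup Y_1$. Here $Y_1$ carries $k$ branch points and at most one of the three special points. Give the node thickness 1. Choose the roles of the forms so that the discriminant and the resultant in the numerator involve special points on $Y_0$. The logarithmic order of $\bigwedge db_i$ is $k$ if $Y_1$ carries a special point, and $k-1$ otherwise.

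The source is a tree. Root it at a component over $Y_0$, and use a coordinate on that component. The three forms, their Jacobian and all their linear factors can then be taken primitive. The valuation of the determinant of two linear factors is the total thickness of the nodes separating both their zeros from the root.

A node of ramification index $d$ has thickness $1/d$. Let the part beyond it have degree $m$ over $Y_0$ and $m'=m+\epsilon d$ over $Y_1$. Here $\epsilon=1$ if the next component lies over $Y_1$, and $\epsilon=-1$ otherwise. By Riemann–Hurwitz, this part contains $m+m'-1$ of the $z_i$. Let $m^2-1+P$ be the number of pairs of zeros in it that occur in $R$. The node contributes
$$\frac1d\Big(2m(m-1)+m^2-\tbinom{m+m'-1}2-(m^2-1+P)\Big)=\frac{m-P}d-2\epsilon m-\frac d2+\frac{3\epsilon}2 .$$
A component $u$ over $Y_1$ with $s$ nodes has $\sum\epsilon m=0$ and $\sum\epsilon=2-s$. It accounts for $\sum d+s-2$ of the $k$ branch points. Put
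$$c_u=1+\sum_{\text{nodes of }u}\Big(\frac{d-1}2+\frac{m-P}d\Big).$$
The logarithmic order of $\eta$ is $\sum c_u$ if $Y_1$ carries a special point, and $\sum c_u-1$ otherwise. If $s=1$, then $m=0$. If $s\ge2$, then $1\le m\le17$ at every node of $u$.

Suppose that $Y_1$ has no special point, so that $k\ge2$. For $s\ge2$ we have $P\le p(m)<m$, so $c_u>1$. For $s=1$ we have $c_u=(d+1)/2-1/d$. This is $0$ for $d=1$, is $1$ for $d=2$, and exceeds $1$ for $d\ge3$. Hence $\sum c_u>1$.

Suppose that $Y_1$ has a special point, so that $k\ge1$. For $s=1$ we have $P\le1+\binom d2$, so $c_u\ge1-1/d$. It remains to prove $c_u>0$ for $s\ge2$.

If the special point belongs to $F$ or $G$, then $P\le m^2/12-m/2+1+c(m'^2-m^2)$, with $c=1/4$ or $1/3$. Since $m(18-m)/12-1\ge5/12$,
$$c_u\ge1+\sum\Big(\frac d6-\frac12+\frac5{12d}\Big)>0 .$$
If it belongs to $H$, then $P\le p(m)+\binom{m'}2-\binom m2$, and so
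$$c_u\ge2-s+\sum\frac{m-p(m)}d .$$
At the $s-1$ nodes with $\epsilon=-1$ we have $d\le m$ and $p(m)\le m^2/17$, and their values of $m$ sum to at most 17. They therefore contribute at least $s-2$. The remaining node contributes a positive amount. ∎

### 1.4. The ranks $(18,18)$

**Proposition 1.5.** *On $C_{36}$, take the twisted cycle $E_0\to E_1\to E_0(1)$. Let $\gamma$ have ranks $(18,18)$, with every label occurring once. Then $\operatorname{top}\Omega(\gamma)$ is regular at $q=1$, with nonnegative value. The value is positive for some $\gamma$.*

*Proof.* *Step 1: reduction to indecomposables.* For classes $\beta_0,\beta_1$ on any $C_t$ and $m\in\{0,1,2\}$, consider sums
$$\sum_{E_0,E_1}\frac{\phi_0(E_0)\,\phi_1(E_1)\,q^{m\hom(E_0,E_1)}}{|\mathrm{Aut}\,E_0|\,|\mathrm{Aut}\,E_1|},$$
where the $\phi_v$ are constructible, $\mathbb Q(q)$-valued and of bounded support. Call the sum *complete* if $\phi_v=1$ on indecomposables. Let $J_m$ be the sum over indecomposables alone. It is finite, since their types have no gap. For large $T$, the sum $M_T$ is complete for a 3-cycle with one zero vertex ($m=1$) and for the Kronecker quiver ($m=2$).

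First take ranks $(17,18)$ or $(18,17)$. By Lemma 1.1, only pairs of simple bundles can depend on 34 or more parameters. They form a product of two unirational spaces, of total dimension at most 35. Any 34-dimensional proper subvariety where $\phi_0$ or $\phi_1$ differs from its generic value is uniruled. Hence every sum is $\equiv c(q)J_m$, with $c=1$ for a complete sum.

Moreover $J_m\equiv0$ in these ranks. For $m=0$ this follows because $M_T$ is Tate at one vertex. For $m=1,2$ it follows from Proposition 1.3, since the products in (1.2) have level at most 33.

Now take ranks $(18,18)$. A family of pairs with a decomposable member has at most 33 parameters, unless that member is a line bundle plus a simple bundle of rank 17. Those families give sums of the kind just treated. So complete sums are $\equiv J_m$. A product in (1.2) either has level at most 33 by Lemma 1.1, or is a Tate multiple of a sum of ranks $(17,18)$ or $(18,17)$. Thus $\Omega\equiv M_T$.

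It follows that $J_0\equiv0$ and, by Proposition 1.3 with $a=3$, that $J_1\equiv0$. Writing $h=\hom(E_0,E_1)$, we obtain
$$J_2\equiv\sum_{E_0,E_1\text{ indecomposable}}\frac{(q^h-1)(q^h-q)}{|\mathrm{Aut}\,E_0|\,|\mathrm{Aut}\,E_1|}.\tag{1.4}$$

*Step 2: coarsening the flags.* For the given $\gamma$ the two sets of labels are disjoint. Hence $\hom(E_1,E_0(1))=\hom(E_1,E_0\otimes\omega)=h-\chi(E_0,E_1)$. Up to a power of $q$, therefore, $\Omega(\gamma)$ is congruent to any complete sum with $m=2$.

View the flags as periodic chains of lattices. Keep only the indices $k$ such that $k$ is a label of $E_0$ and $k+1$ is a label of $E_1$, modulo 36. This does not change $\mathrm{Hom}(E_0,E_1)$. It produces classes $\beta_0,\beta_1$ on some $C_t$ with $t\le18$, all of whose multiplicities at $D$ are positive. Choose the supports of the $\phi_v$ to be pulled back from $C_t$. Then $\Omega(\gamma)\equiv c(q)J_2(\beta_0,\beta_1)$, where $c$ is a power of $q$ times a product of $q$-factorials.

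Replacing $(E_0,E_1)$ by $(E_1,E_0\otimes\omega)$ if necessary, we may assume $\chi:=\chi(\beta_0,\beta_1)\le0$. We claim that the indecomposable pairs with $h\ge2$ depend on at most 34 parameters. Granting this, (1.4) gives
$$(\operatorname{top}J_2)(1)=\sum_Z h_Z(h_Z-1)\,p_g(Z)\ge0,\tag{1.5}$$
where $Z$ runs over the 34-dimensional components and $h_Z$ is the generic value of $h$.

*Step 3: maps of lower rank.* Suppose that $Z$ is a component of dimension $z\ge35$. Its general members are simple, by Lemma 1.1. Define $d$ by $38-d=\sum_v(1-\chi(\beta_v,\beta_v))$. Then $d\le3$, which forces $t\in\{17,18\}$.

The stack of maps $E_0\to E_1$ with image of class $\iota$ is built from the kernel, the image, the cokernel and two extensions. It is smooth of dimension $36-d+\Phi(\iota)$, where
$$\Phi(\iota)=\chi(\beta_0,\iota)+\chi(\iota,\beta_1)-\chi(\iota,\iota).$$
The maps over $Z$ form a stack of dimension $z+h-2\ge35$. So the general one has $\Phi(\iota)\ge d-1$. We show that this is impossible if $\iota$ has rank $\rho$ with $1\le\rho\le17$.

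At a marked point, let $x,y,\zeta$ be the multiplicity vectors of $\beta_0,\beta_1,\iota$ minus their means. Let $\pi$ be the cyclic shift, suitably oriented, and put $b(x,y)=x\cdot(1-\pi)^{-1}y$. With ordinary points of degree 1, Riemann–Roch reads
$$\chi(\beta,\beta')=r\deg\beta'-r'\deg\beta-rr'\Big(\frac1{12}-\frac1{2t}\Big)+\sum_{\text{points}}b .$$
With $s=\rho/18$, it gives
$$\Phi(\iota)=s\chi-\rho(18-\rho)\Big(\frac1{12}-\frac1{2t}\Big)+\sum_{\text{points}}L,\qquad L=b(x,\zeta)+b(\zeta,y)-\tfrac12|\zeta|^2-s\,b(x,y).$$
Completing the square and using $b(x,y)+b(y,x)=x\cdot y$, we get
$$2L\le(1-s)\,|(1-\pi)^{-1}(y-\pi x)|^2+s\,|(1-\pi)^{-1}(y-x)|^2 .\tag{1.6}$$
Let $d'$ be the sum of $(|x|^2+|y|^2)/2$ over the points of orders 2 and 3. By (1.6), these points contribute at most $2d'/3$.

If $t=18$, then $d=d'$. At $D$ we have $x=y=0$ and $|\zeta|^2\ge\rho-\rho^2/18$. Hence
$$\Phi(\iota)\le-\frac{\rho(18-\rho)}{12}+\frac{2d}3<d-1.\tag{1.7}$$

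If $t=17$, then $d=d'+2$, and at $D$ both $x$ and $y$ are basis vectors minus their means. The vectors on the right of (1.6) are centred indicator functions of intervals, so $L\le36/17$. For $2\le\rho\le16$ this gives
$$\Phi(\iota)\le-\frac{88}{51}+\frac{36}{17}+\frac{2d'}3<d-1.$$
For $\rho=1$ or $17$, either $\zeta$ or $x-\zeta$ is again a centred basis vector. On such vectors $|b|\le8/17$ and $b(x,x)=8/17$, and substitution gives $L\le1/2$. So $\Phi(\iota)\le-11/12+1/2+2d'/3<d-1$.

Thus the general map is injective, and $d-1\le\Phi(\beta_0)=\chi\le0$. Then $t=18$, and one of the two classes has constant multiplicity vectors. So $\chi=18(\Delta-1)$, where $\Delta=\deg\beta_1-\deg\beta_0\in\frac16\mathbb Z$. Hence $\chi=0$ and $\Delta=1$. If $d=1$, the multiplicities differ by moving one unit at one point, and $\Delta$ is not an integer. Therefore $d=0$, and $\beta_1-\beta_0$ is the class of an ordinary point. Since $\chi=0$, the same argument shows that the general map $g:E_1\to E_0\otimes\omega$ is injective.

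*Step 4: pencils.* Suppose that the general pair in $Z$ has a nonzero map $f_0$ with kernel $K\ne0$. By (1.7), the smooth stack containing $f_0$ has dimension at most 34. Its part over $Z$ has dimension at least $z-1\ge34$, so it contains a neighbourhood of a general such $f_0$.

Deform $E_0$ by any class in $\mathrm{Ext}^1(E_0,K)$, keeping $E_1$ fixed. The map $f_0$ deforms too, so we stay in $Z$, where $h$ is locally constant. An injective $f:E_0\to E_1$ therefore deforms as well. This says that $f$ induces zero on $\mathrm{Ext}^1(E_0,K)\to\mathrm{Ext}^1(E_0,E_1)$. By Serre duality $gf|_K=0$ for all $g$, which is absurd.

So all nonzero maps are injective. The determinant of a pencil of them has bidegree $(1,18)$ on $\mathbb P^1\times\mathbb P^1$, with no factor in the pencil variable alone. It defines the graph of a map $j:\mathbb P^1\to\mathbb P^1$ of degree 18. On each lattice of the parabolic structure, the cokernel of the pencil is a line bundle on this graph. Successive lattices divide the three special fibres into divisors of degrees $(9,9)$, $(6,6,6)$ and $(1^{18})$.

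The pair is recovered as $(j_*\mathcal O(c-1),j_*\mathcal O(c))$ with the induced filtrations, where $c$ is fixed by the class. Conversely, all such data define a pair with a pencil. They depend on 34 parameters, which contradicts $z\ge35$ and proves the claim.

Finally, these classes $\beta_0,\beta_1$ arise from a $\gamma$ with alternating labels, and the construction maps $W$ to the locus $h\ge2$. Its fibres are images of open subsets of Grassmannians. By Proposition 1.4, $W$ is not uniruled, so the map is generically injective.

Twisting by $\mathcal O(D/18)$ turns the bundle $E_0$ of a point of $W$ into the bundle $E_1$ of the point with the $H_i$ cyclically permuted. If either were generically decomposable, both would be, leaving at most 32 parameters. So $W$ is birational to a component in (1.5), and that sum is positive. ∎

## 2. Class numbers of maximal unipotent subgroups

### 2.1. Flags along the cusp

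Let $G$ be $GL_N$ or a split group $Sp_N$ or $SO_N$. Let $B=TU$ be its upper triangular Borel subgroup, and let $\mathfrak u^-$ be opposite to $\mathfrak u$. Parametrize the cusp by $X=\varpi^2$, $Y=\varpi^3$. Define
$$V_G=\{(\xi,y)\in\mathfrak u^-\times\mathfrak g(S/S_{\ge73}) : y(0)\in\mathfrak u,\ \ e^{-\varpi\xi}\,y(\varpi^2,\varpi^3)\,e^{\varpi\xi}\in\mathfrak b\bmod\varpi^{73}\}.$$
The ring of the cusp lacks only the monomial $\varpi$. Hence $V_G$ is a vector bundle over $\{(\xi,y_0)\in\mathfrak u^-\times\mathfrak u:[\xi,y_0]\in\mathfrak b\}$. Since $\mathfrak g/\mathfrak b=\mathfrak u^*$, this base has as many points as there are commuting pairs in $\mathfrak u$. Therefore
$$|V_G|=q^{*}\,k(U(q)),\tag{2.1}$$
where the exponent is a quadratic polynomial in the rank within each family.

Let $\hat S=k[[X,Y]]$. A *flagged module* is a free $\hat S$-module with a complete flag in its fibre over $k((\varpi))$. For $G\ne GL_N$ it also carries a nondegenerate form, the flag is self-dual, and endomorphisms are taken skew-adjoint. Every flagged module is isomorphic to $\hat S^N$ with the standard flag moved by some $e^{\varpi\xi}$. Isomorphisms, reduced at the origin, give exactly the action of $B$ on $\mathfrak g/\mathfrak b$. (For odd orthogonal groups the two discriminants and the automorphism $-1$ cancel in masses.)

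Assume $N\le73$. Call $y$ *deep* if, for each $j$, the $j$-th coefficient of its characteristic polynomial has weighted order at least $j$. A direct sum is deep exactly when its summands are. The deep part of $V_G$ satisfies
$$|V_G^{\rm deep}|=q^*(q-1)^{\operatorname{rk}G}\sum_{\mathcal M}\frac{\operatorname{vol}\{y\in\operatorname{End}\mathcal M\text{ deep}\}}{\operatorname{vol}\operatorname{Aut}\mathcal M},\tag{2.2}$$
where $\mathcal M$ runs over flagged modules and the two Haar measures agree on small congruence subgroups.

### 2.2. Deep endomorphisms and Higgs bundles

Take the stacky blow-up of $\operatorname{Spec}\hat S$ with weights $(2,3)$. Extract an $N$-th root along the strict transform of the cusp and a square root $\Sigma$ of the exceptional curve. Flagged modules are bundles on the complement of $\Sigma$. A *model* is an extension $\mathcal E$ to a bundle across $\Sigma$. By reflexivity, models correspond to lattices at the generic point of $\Sigma$.

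The conormal bundle of $\Sigma$ is $\mathcal O(\frac12)$, and $E=\mathcal E|_\Sigma$ has the form $E'\oplus E''(\frac12)$ with $E',E''$ on $C_N$. Each label occurs once. An endomorphism $y:\mathcal E\to\mathcal E(-2\Sigma)$ induces a Higgs field $\varphi:E\to E(1)$.

Choose $3>\alpha_1>\dots>\alpha_N>-3$, and give $\ell(w,i)$ degree $w+\alpha_i$. For $GL_N$, take $1,\alpha_1,\dots,\alpha_N$ linearly independent over $\mathbb Q$. Otherwise impose only the relations $\alpha_{N+1-i}=-\alpha_i$. Call a model *good* for $y$ if $y\mathcal E\subset\mathcal E(-2\Sigma)$ and the Harder–Narasimhan slopes of $(E,\varphi)$ lie in $[-\frac14,\frac14)$. The next lemma adapts the optimal extensions of Chen and Sun [CS], which are based on Langton's modifications.

**Lemma 2.1.** *An endomorphism is deep if and only if it has a good model. This model is unique, and it is self-dual if $G\ne GL_N$.*

*Proof.* Deepness says that $y$ divided by an equation of $2\Sigma$ is integral, that is, preserves a lattice. Twist such a model so that all slopes are $\ge-\frac14$. An elementary modification along the part of slope $\ge\frac14$ lowers that part by $\frac12$ and keeps the rest. Repeating this gives a good model.

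Given two good models, the least $j$ with $\mathcal E\subset\mathcal E'(j\Sigma)$ yields a nonzero Higgs map $\mathcal E|_\Sigma\to\mathcal E'|_\Sigma(-j/2)$. So $j\le0$, and by symmetry the models coincide.

Now let $G\ne GL_N$. The dual model has slopes in $(-\frac14,\frac14]$, and the model with this property is also unique. Suppose that $E$ has a stable factor $P$ of slope $-\frac14$. Its slope is rational, so its set of labels is symmetric. The dual model then has both $P^\vee$ and, by a modification, $P(\frac12)$ among its factors. They have the same labels but lie in different summands of $E'\oplus E''(\frac12)$, which is impossible. So the dual model is good. ∎

**Lemma 2.2.** *The sum in (2.2) is a finite sum, over the Harder–Narasimhan types of good Higgs bundles, of powers of $q$ times products of masses of stable Higgs bundles. For $G\neq GL_N$, the product runs over the factors of positive slope and includes the mass of a stack $\mathcal H$ of self-dual semistable Higgs bundles.*

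*Proof.* By Lemma 2.1 we may sum instead over models $\mathcal E$, counting the $y$ for which $\mathcal E$ is good. Good Higgs bundles form a bounded family. So beyond a fixed infinitesimal neighbourhood of $\Sigma$, models extend uniquely and their endomorphisms lift. Up to a power of $q$ depending on the class of $E$, the sum is thus the mass of good Higgs bundles on that neighbourhood.

Extension from one neighbourhood to the next is governed by the complex
$$\mathcal End\,E(j/2)\xrightarrow{[\varphi,\cdot]}\mathcal End\,E(j/2+1),\qquad j\ge1,$$
or by its skew-adjoint summand. Its $\mathbb H^2$ is dual to the Higgs maps $E\to E(-j/2)(-D/N)$, and these vanish for slope reasons. Each step therefore multiplies the mass by $q^{-\chi}$.

The same vanishing holds for extensions of a Harder–Narasimhan factor by factors of higher slope. This gives the product formula. ∎

We use Yokogawa's theorem that the Hitchin map on the moduli space of semistable parabolic Higgs bundles is proper [Yo, Corollary 5.12].

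**Lemma 2.3.** *The masses of the stable Higgs bundles in Lemma 2.2 are Tate. So are the masses of graded stable Higgs bundles of a given graded class, with $\varphi$ of nonzero weight. Moreover $\operatorname{top}|\mathcal H|\in\mathbb N[q]$.*

*Proof.* All these stacks are smooth, by the vanishing of $\mathbb H^2$ for $j=0$. On a moduli space of stable objects, scaling $\varphi$ has limits and a projective fixed locus. By the Białynicki-Birula decomposition, it suffices to treat a fixed component $X$. It parametrizes graded stable objects, and it has a universal family because labels have multiplicity one.

We apply the diagonal argument of Ellingsrud–Strømme and Beauville [Be]. On $X\times X$, the complex computing graded Ext groups has no $\mathrm{Ext}^2$, and $\mathrm{Hom}$ is nonzero exactly on the diagonal. By Porteous' formula, a positive multiple of the diagonal is a Chern class of this complex. Since $C_N$ has a full exceptional collection [GL], this class is a sum of exterior products of algebraic classes. So $H^*(X,\mathbb Q)$ is algebraic.

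An object of $\mathcal H$ has no isotropic Higgs subbundle of slope zero: a stable one would have symmetric labels, and these would occur twice. Hence automorphism groups are finite. Limits over a discrete valuation ring with uniformizer $\pi$ are also unique, since two different ones would give a nonzero map with isotropic image.

If the characteristic polynomial is integral, Yokogawa's theorem gives semistable limits after a finite extension. Choose one, $\mathcal L$, maximal subject to $\mathcal L\subset\mathcal L^\vee$. Sums and intersections of semistable lattices are semistable, so maximality gives $\pi\mathcal L^\vee\subset\mathcal L$. Then $\mathcal L+\sqrt\pi\,\mathcal L^\vee$ is a self-dual semistable limit.

So $\mathcal H$ is a smooth Deligne–Mumford stack which scaling contracts onto a proper substack. Its cohomology is therefore pure, and classes of type $(34+j,j)$ occur only in even degree. ∎

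### 2.3. Graded objects

Now let $G=GL_N$ with $N\le36$. Let $\delta\in(0,1)$ have denominator $a$. A $\frac1a\mathbb Z$-graded flagged module with an endomorphism of degree $\delta$ is a representation of a twisted cycle on $C_N$. Its vertices form $\frac1a\mathbb Z/\mathbb Z$, and its arrows are $v\to v+\delta$. For $\delta=\frac12$ this is the cycle of Proposition 1.5.

We use only types with distinct labels. These are functions $w:I\to\frac1a\mathbb Z$ with $I\subset\{1,\dots,N\}$, of degree $\sum(w_i+\alpha_i)$. Types with disjoint labels have different slopes. The group $\frac1a\mathbb Z$ acts by shifts $w\mapsto w(s)$, preserving $M$ and $\Omega$. Define $M^{\rm nil}$ and $\Omega^{\rm nil}$ by counting only nilpotent endomorphisms. Formula (1.1) and Lemma 1.2 still hold for them.

**Lemma 2.4.** *Each $\Omega^{\rm nil}(\gamma)$ is Tate.*

*Proof.* A nilpotent $y$ is deep. Its good model is unique, hence equivariant for the grading. So $(E,\varphi)$ is graded, with $\varphi$ of nonzero weight because $\delta\ne1$. Let $\sigma$ be the set of graded classes of its stable factors. It determines $\gamma$ additively. Take invariant parts in the proof of Lemma 2.2; only finitely many $j$ contribute. By Lemma 2.3, the mass of objects with given $\sigma$ is Tate.

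Compare the good model with the pull-back of the free module. Their restrictions to $\Sigma$ lie in bounded families. The uniqueness argument of Lemma 2.1 therefore shows that each model lies in a bounded twist of the other. This has two consequences. First, each of $w$ and $\sigma$ determines the other up to finitely many choices. Second, if $w$ has a sufficiently large gap, the off-diagonal part of $y$ vanishes to high order along $\Sigma$, so the good model is the direct sum of the good models of the two parts.

Thus (1.1) and Lemma 1.2 hold for the series refined by pairs $(w,\sigma)$. Its slope factorization has finitely many terms of class $\gamma$. Summing them first over $\sigma$ gives $\Omega^{\rm nil}(\gamma)$. Summing first over $w$ gives finitely many coefficients of the factorization of a series with Tate coefficients. ∎

Write $V_I$ for $V_{GL}$ on the index set $I$. Let $(q-1)^{|I|}v(w)$ be the number of its points that are *graded by $w$*: this means that $\xi_{ij}=0$ unless $w_i-w_j=1$, and that $y_{ij}$ is homogeneous of degree $\delta+w_i-w_j$. Such a point is deep exactly when its homogeneous lifts are nilpotent. Define $v^{\rm nil}(w)$ by counting these.

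Put $\chi_{ij}(d)=\chi(\ell(0,j),\ell(d,i))$ for $d\in\mathbb Z$, and $\chi_{ij}(d)=0$ otherwise.

**Lemma 2.5.** *We have $v(w)=q^{\nu(w)}M(w)$ and $v^{\rm nil}(w)=q^{\nu(w)}M^{\rm nil}(w)$. Here $\nu(w)=\sum_{i,j}\nu_{ij}(w_i-w_j)$, where $\nu_{ij}(d)$ vanishes for $d\ll0$ and equals $\chi_{ij}(d)-\chi_{ij}(d+\delta)$ for $d\gg0$.*

*Proof.* Bundles of type $w$ correspond to the orbits of the degree zero part $B_0$ of $B$ on the graded $\xi$. The endomorphisms of degree $c$ that vanish at the origin form a space of dimension $\sum\kappa_{ij}(c+w_i-w_j)$, where $\kappa_{ij}(d)=\chi_{ij}(d)$ for $d\ge2$ and is zero otherwise. For $c=0$ this measures the kernel of the map from $\mathrm{Aut}\,E$ onto the stabilizer of $\xi$. Accounting also for $|B_0|$ and for the truncation of $y$, we find
$$\nu_{ij}(d)=\mathbf 1_{d=0,\,i<j}+\kappa_{ij}(d)-\mathbf 1_{d+\delta\ge73}\,\chi_{ij}(d+\delta).\qquad∎$$

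### 2.4. The first order term at $q=1$

Attach to $(\xi,y)\in V_{GL_m}$ the graph that joins $i$ and $j$ when an entry of $\xi$ or $y$ between them is nonzero. Let $c_m$ be the number of points with connected graph. Decomposing into components gives
$$\sum_m|V_{GL_m}|\frac{z^m}{m!}=\exp c(z),\qquad c(z)=\sum_{m\ge1}c_m\frac{z^m}{m!}.\tag{2.3}$$
The same identity holds for deep points when $m\le73$. So $c_m^{\rm deep}$ is Tate, by (2.2) and Lemmas 2.2 and 2.3. The torus $T/\mathbb G_m$ acts freely on connected points, so $(q-1)^{m-1}$ divides $c_m$. Write
$$c_m=c_m^{\rm deep}+(q-1)^ma_m .$$

**Proposition 2.6.** *For $m\le73$, $a_m$ is regular at $q=1$. For $m\le35$, $a_m(1)$ has level at most $16m/17$. Moreover $\operatorname{top}a_{36}(1)>0$.*

*Proof.* Let $(\lambda,\lambda')\in\mathbb G_m^2$ act by $\xi\mapsto\lambda\xi$ and $y(X,Y)\mapsto\lambda'y(\lambda^2X,\lambda^3Y)$. Stratify the connected non-deep points according to which coordinates vanish. The torus $T/\mathbb G_m\times\mathbb G_m^2$ has dimension $m+1$ and a constant stabilizer on each stratum. Each stratum is the product of an orbit and a variety.

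For some $j$, the $j$-th coefficient of the characteristic polynomial has a term of degree $d$ with $0<d<j$. So stabilizers have dimension at most one, and $a_m$ is regular. They have dimension one exactly for the points graded by some $w$, with $\delta=d/j$ and $w$ unique up to shift. For $m\le36$ we get
$$a_m(1)=\sum_{\delta}\ \sum_{w\bmod\text{shift}}\big(v_c(w)-v_c^{\rm nil}(w)\big)(1),\tag{2.4}$$
where the subscript $c$ restricts to connected points.

Fix $\delta$. For disjoint types with $w'$ of larger slope than $w''$, put
$$\varepsilon(w',w'')=\nu(w'\sqcup w'')-\nu(w')-\nu(w'')-\langle w'',w'\rangle,$$
and extend symmetrically. By Lemma 2.5 and the definition of $\Omega$,
$$v(w)=\sum_{w=\bigsqcup w^k}\ \prod_kq^{\nu(w^k)}\Omega(w^k)\prod_{k<l}q^{\varepsilon(w^k,w^l)}.$$
Writing $q^\varepsilon=1+(q^\varepsilon-1)$, as in Mayer's cluster expansion, gives
$$v_c(w)=\sum_{w=\bigsqcup w^k}\ \prod_kq^{\nu(w^k)}\Omega(w^k)\sum_{\Gamma}\ \prod_{kl\in\Gamma}\big(q^{\varepsilon(w^k,w^l)}-1\big),\tag{2.5}$$
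where $\Gamma$ runs over the connected graphs on the parts. The same formula holds in the nilpotent case.

Both $(q-1)v_c$ and $v_c-v_c^{\rm nil}$ are regular at $q=1$. By induction in (2.5), so are $(q-1)\Omega$ and $\Omega-\Omega^{\rm nil}$. Hence $(v_c-v_c^{\rm nil})(1)$ is a sum over trees with one marked vertex. The marked vertex has weight $(\Omega-\Omega^{\rm nil})(1)$, the other vertices have weight $((q-1)\Omega^{\rm nil})(1)$, and the edges have weight $\varepsilon$.

In (2.4) we may sum over each part modulo shift, and then over the relative shift along each edge. The edge weight becomes $\sum_s\varepsilon(w'(s),w'')$. We claim that this depends only on the classes $\gamma',\gamma''$ of the two types.

Let $s_0$ be the real shift at which their slopes agree. For labels $i$ of $w'$ and $j$ of $w''$, put $d=w_i+s-w_j$. The terms belonging to the ordered pair $(i,j)$ are
$$\nu_{ij}(d)-\mathbf 1_{s>s_0}\big(\chi_{ij}(d)-\chi_{ij}(d+\delta)\big).$$
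By Lemma 2.5 they vanish for large $|s|$. Their sum over $s$ telescopes to a constant depending only on $i,j$, minus $\sum_{s_0<s\le s_0+\delta}\chi_{ij}(d)$. Summed over $i,j$, this last expression is $\sum_{s_0<s\le s_0+\delta}\sum_v\chi(\gamma''_v,\gamma'(s)_v)$. The pairs $(j,i)$ behave in the same way. Since a class determines its labels, the claim follows.

We can now sum each vertex weight over the types in a class. By Lemma 2.4, the unmarked vertices give rational numbers. So $a_m(1)$ is a finite rational combination of the values $(\Omega(\gamma)-\Omega^{\rm nil}(\gamma))(1)$ of rank at most $m$, and each class of rank $m$ modulo shift has coefficient 1. Propositions 1.3 and 1.5 finish the proof. ∎

### 2.5. The class numbers

**Theorem 2.7.** *Let $G_n$ run through one of the families $GL_n$, $Sp_{2n}$, $SO_{2n+1}$, $SO_{2n}$, and let $U_n$ be a maximal unipotent subgroup of $G_n$. Then $k(U_n(q))$ is Tate for at most 35 values of $n\ge1$. In particular, it is not Tate for some $n\le36$.*

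*Proof.* Write $\sum_n|V_{G_n}|z^n/n!=\exp(c_1z+\Lambda(z))$, noting that $c_1$ is a power of $q$. We first show that $\Lambda$ is not Tate modulo $(q-1)^{37}$. For $GL_n$ this follows from (2.3) and Proposition 2.6.

In the other families, the roots occurring in $(\xi,y)$ form a signed graph on $n$ vertices. A balanced component with $m$ vertices is a connected point for one of $2^{m-1}$ subgroups $GL_m$. Therefore
$$\sum_n|V_{G_n}|\frac{z^n}{n!}=\Big(\sum_m\Delta_m\frac{z^m}{m!}\Big)\exp\frac{c(2z)}2,\tag{2.6}$$
where $\Delta_m$ counts the points of $V_{G_m}$ with finite stabilizer in $T$. It is divisible by $(q-1)^m$. Let $d_m$ be the value of the quotient at $q=1$.

For $m\le36$, scaling $y$ shows that the non-deep points contribute a multiple of $(q-1)^{m+1}$ to $\Delta_m$. So $d_m$ can be computed from the deep version of (2.6). By (2.2) and Lemmas 2.2 and 2.3, $\operatorname{top}\Delta_m^{\rm deep}$ is a $\mathbb Q(q)$-combination of the polynomials $\operatorname{top}|\mathcal H|\in\mathbb N[q]$ for groups of rank at most $m$. Those of rank $m$ have coefficient $q^*(q-1)^m$. Consequently the first nonzero number among $\operatorname{top}d_1,\dots,\operatorname{top}d_{36}$, if there is one, is positive.

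Suppose that $\Lambda$ is Tate modulo $(q-1)^{37}$. Replace $z$ by $z/(q-1)$, discard Tate terms in the logarithm of (2.6), and set $q=1$. Modulo $z^{37}$ we obtain
$$\sum_md_m\frac{z^m}{m!}=\theta(z)\exp\Big(-\sum_m2^{m-1}a_m(1)\frac{z^m}{m!}\Big),\qquad\theta\in1+z\mathbb Q[[z]].$$
Since $16\cdot36/17<34$, Proposition 2.6 gives $\operatorname{top}d_m=0$ for $m\le35$ and $\operatorname{top}d_{36}<0$. This is a contradiction.

In all four families, let $j\le36$ be the least order in $q-1$ at which $\Lambda$ is not Tate. The series $\Lambda$ vanishes at $q=1$. Its coefficient of $z^m$ is divisible by $(q-1)^{m-1}$, and for $m\le37$ the non-Tate part is divisible by $(q-1)^m$. So the non-Tate part of $\exp\Lambda(z/c_1)$ begins with $(q-1)^j\sum_{m=1}^jg_mz^m/m!$, where the $g_m$ are not all zero.

The non-Tate part of $|V_{G_n}|/c_1^n$ at order $j$ is then $\sum_{m=1}^j\binom nmg_m$. This is a nonzero polynomial in $n$ of degree at most 36 that vanishes at $n=0$. It has at most 35 positive roots, and (2.1) concludes the proof. ∎

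**Corollary 2.8.** *In each family, the following hold for all but at most 35 values of $n$.*

1. *There is no modulus $N$ such that $k(U_n(q))$ agrees with a polynomial on the prime powers $q\equiv1\pmod N$.*
2. *For a set of primes $p$ of positive density, $k(U_n(p^f))$ is not a polynomial in $p^f$.*

*Proof.* Take $n$ for which $|V_{G_n}|$ is not Tate. Assertion (1) is Katz's theorem over a localization of $\mathbb Z[\zeta_N]$.

For (2), consider the Galois action on the $\ell$-adic cohomology $H_c^*(V_{G_n})$, together with the cyclotomic character. Choose a Galois number field $K$ over which the Zariski closure $\mathcal G$ of the image is connected. Suppose that $|V_{G_n}(\mathbb F_{p^f})|=P(p^f)$ for all $f$, with $p$ large. Then the coefficients of $P$ are virtual multiplicities of Frobenius eigenvalues, so $P$ belongs to a finite set independent of $p$.

For each such $P$, the equation between the trace and $P$ defines a closed, conjugation-invariant subset of $\mathcal G$. It is proper, by Katz's theorem over a localization of $\mathcal O_K$. By the $\ell$-adic Chebotarev theorem [Se], the primes of $K$ whose Frobenius lies in such a subset have density zero. So (2) holds for almost all primes that split completely in $K$. ∎

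For $GL_n$, sixteen of the exceptional values are $n=1,\dots,16$ [PS]. Hence Higman's conjecture first fails for some $n$ with $17\le n\le36$, and it holds for at most 19 values $n\ge17$. For Borel subgroups the method gives a specific group.

**Corollary 2.9.** *The number of conjugacy classes of the Borel subgroup $B_{36}(q)$ of $GL_{36}(\mathbb F_q)$ is not a polynomial in $q$.*

*Proof.* By Mozgovoy's formula [Mo], there are functions $A_n(q)$ such that, with $A(z)=\sum A_nz^n/n!$,
$$\sum_n\frac{k(U_n(q))}{(q-1)^n}\frac{z^n}{n!}=\exp\frac{A(z)}{q-1},\qquad\sum_nk(B_n(q))\frac{z^n}{n!}=\exp\big((q-1)A(z)\big).$$
Expand the quadratic power of $q$ in (2.1) as in (2.5), using (2.3). This shows that $A_n$ is regular and Tate at $q=1$. Its non-Tate part at first order is that of $a_n(1)$ plus a rational combination of the $a_m(1)$ with $m<n$. Therefore
$$\operatorname{top}k(B_{36}(q))=(q-1)^2\operatorname{top}a_{36}(1)+O\big((q-1)^3\big),$$
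which is nonzero by Proposition 2.6. ∎
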